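\documentclass[12pt, a4paper]{amsart}
\usepackage[left=3cm,top=3.5cm,right=3cm]{geometry}
\usepackage{amssymb, parskip, hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ho}{\mathbb{H}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Hess}{Hess}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Hot spots of convex domains in $\mathbb H^n$]
{The failure of the hot spots conjecture for convex domains in $\mathbb H^n$, $n\geq 6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n\geq 6$, we construct smooth convex domains in $\mathbb H^n$ whose second Neumann eigenvalue is simple and arbitrarily small, and whose second eigenfunction attains its maximum only at points arbitrarily far from the boundary.
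\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be a bounded, geodesically convex domain in the hyperbolic space $\Ho^n$, and let $0=\mu_1<\mu_2\leq\mu_3\leq\cdots$ be the eigenvalues of $-\Delta$ on $\Omega$ with Neumann boundary conditions. The \emph{hot spots} of an eigenfunction $u$ for $\mu_2$ are the points where it attains its maximum. Rauch's \emph{hot spots conjecture} \cite{Rauch,BB} predicts that they lie on the boundary. Its weakest form asks only that some second eigenfunction satisfy
\[
\max_{\overline\Omega}u=\max_{\partial\Omega}u \quad\text{and}\quad \min_{\overline\Omega}u=\min_{\partial\Omega}u .
\]

Most of the work on this question concerns Euclidean space. The conjecture fails for planar domains with holes \cite{BW,Burdzy}. After results for special classes, such as \cite{JN,JM}, a proof for smooth simply connected planar domains was given in \cite{OpenAI}. Atar and Burdzy \cite{AB} found a starlike counterexample in $\R^3$. For convex domains, de Dios Pont \cite{dDP} showed that the conjecture fails in all sufficiently high dimensions. Shrinking his examples gives small convex counterexamples in $\Ho^n$ in the same dimensions, with very large $\mu_2$.

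In the hyperbolic plane, all the results are positive. Hatcher treated non-acute triangles \cite{Hatcher1}. Adapting a method of Miyamoto \cite{Miyamoto}, he then proved the conjecture for convex domains with $\mu_2\leq 1/4$, and so for all convex domains of large area \cite{Hatcher2}. Deng, Jiang, Yang, and Zou \cite{DJYZ} recently proved it for all bounded simply connected Lipschitz domains in $\Ho^2$. One might expect the conjecture to persist for convex domains in $\Ho^n$ when $n$ is moderate, or at least when $\mu_2$ is small. We show that it does not.

\begin{theorem}\label{thm:main}
Let $n\geq 6$. For any constant $D>0$, there is a bounded, strictly convex domain $\Omega\subset\Ho^n$ with smooth boundary such that $\mu_2(\Omega)$ is simple, $\mu_2(\Omega)<1/D$, and a second eigenfunction $u$ satisfies
\[
u(p)<\max_{\overline\Omega}u\qquad\text{for all $p\in\overline\Omega$ with }\dist(p,\partial\Omega)\leq D .
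\]
\end{theorem}

Thus even the weakest form of the conjecture fails for convex domains in $\Ho^n$, $n\geq6$. We know of no published convex counterexample in a space form of dimension as low as six. Theorem \ref{thm:main} also shows that no smallness condition on $\mu_2$ extends Hatcher's theorem to these dimensions, and that hot spots need not stay within a bounded distance of the boundary. Neither fact follows by shrinking a Euclidean example. We do not settle the dimensions $n=3,4,5$.

Our starting point is the work of Bourni, Clutterbuck, Nguyen, Stancu, Wei, and Wheeler \cite{BCNSWW} on the Dirichlet fundamental gap. They observed that a convex domain in $\Ho^n$ can have a neck, of width proportional to $\cosh x$ at distance $x$ from its narrowest point, and that the neck almost decouples the two ends. We sweep such a neck along a long closed curve, so that it separates a large ball from a thin rim. Cooling a central region through narrow passages to a connected outer part is the principle of the nonconvex examples in \cite{BW,DHT,AB}. Small cavities behind narrow necks are also a classical source of low Neumann eigenvalues; see \cite{AHH}. The difficulty here is that convexity rules out the sieves and walls of those examples, and our curve has no symmetry that would make the cooling uniform. We therefore select the width of the neck by a fixed point argument in the manner of Knaster, Kuratowski, and Mazurkiewicz \cite{KKM}.

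We build the domains in Section \ref{sec:domain} and outline the proof in Section \ref{sec:sketch}. Section \ref{sec:eigenvalue} determines the second eigenvalue, and Section \ref{sec:shape} describes the eigenfunction. Theorem \ref{thm:main} is proved in Section \ref{sec:max}. Section \ref{sec:heuristic} explains informally where the dimension six comes from.

\section{The domain}\label{sec:domain}

Set $k=n-2\geq4$. Let $r$ be the distance to a point $p_0\in\Ho^n$, and let $\Sigma$ be the round $(n-1)$-sphere of large radius $L$. We use polar coordinates $(r,\theta)$ with $\theta\in\Sigma$, and write
\[
y=\frac{L}{\sinh r},\qquad\text{so that}\qquad g=dr^2+y^{-2}g_\Sigma,\qquad \coth^2r=1+\frac{y^2}{L^2}.
\]

The domains depend on $L$, on a constant $\alpha\in(0,1)$, on a small $\ve>0$, and on a point $t$ of a simplex. We always take $\ve$ small in terms of $n,\alpha,L$. The constants $c,C>0$, and those implicit in $O(\cdot)$ and $\asymp$, depend only on $n$. Constants marked with a star, and the rates in $o(\cdot)$ and $\sim$ as $\ve\to0$, may also depend on $\alpha$ and $L$. All estimates are uniform in $t$.

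\subsection{A curve that fills the sphere}

\begin{lemma}\label{lem:curve}
For every large $L$, there is a smooth embedded closed curve $\Gamma\subset\Sigma$ such that $d:=\dist_\Sigma(\cdot,\Gamma)\leq C$ on $\Sigma$, the normal exponential map is an embedding on vectors of length less than $20$, and the curvature vector and its derivative have length at most $10^{-3}$.
\end{lemma}

\begin{proof}
We work at unit scale on a large sphere and dilate at the end. Take a maximal $1$-separated set, and join two of its points when their distance is at most $2$. This graph is connected and has bounded degree. A walk around a spanning tree gives a cyclic sequence $(v_j)$ that visits every point a bounded number of times.

Choose successively points $q_j$ within distance $1$ of $v_j$. We require $q_j$ to be at distance at least $c$ from each great subsphere spanned by at most three earlier points $q_i$ lying within distance $100$ of $v_j$. There are boundedly many such subspheres and they have positive codimension, so a volume count allows this choice. Any four of the $q_j$ within distance $50$ of each other then span a uniformly nondegenerate simplex. Hence the closed geodesic polygon through the $q_j$ has sides of length between $c$ and $4$, and its arclength parametrization satisfies $\dist(\gamma(s),\gamma(s'))\geq c\min(1,|s-s'|)$, with $|s-s'|$ measured along the closed curve.

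Round the corners at a small fixed scale. The last inequality persists with a smaller $c$, and the curvature and its derivative are now bounded. So a tube of fixed radius is embedded. Dilating by a large fixed factor proves the lemma.
\end{proof}

Let $\gamma:\R/\ell\mathbb Z\to\Gamma$ be an arclength parametrization. Comparing $\Sigma$ with tubes around $\Gamma$ gives $\ell\asymp|\Sigma|$. Choose an orthonormal normal frame with bounded derivative, and let $(s,z)$, $z\in\R^k$, be the Fermi coordinates on $\{d<20\}$. There $d=|z|$, the volume element is $(1+O(d))\,ds\,dz$, and
\begin{equation}\label{eq:fermi}
|\nabla_\Sigma s|+|\Delta_\Sigma s|\leq C,\qquad \Delta_\Sigma d^2=2k+O(d).
\end{equation}
Away from $\Gamma$, we also have $\nabla_\Sigma s\perp\nabla_\Sigma d$ and $\Hess_\Sigma d\geq-\frac14g_\Sigma$.

\subsection{The neck and the rim}

Let $s_1,\dots,s_N$ be $N=\lfloor\ell\rfloor$ equally spaced points of $\R/\ell\mathbb Z$, and let $\omega(s)=\sum_{j\in\mathbb Z}\sech(s+j\ell)$. For $t$ in the simplex $\mathcal T=\{t_i\geq0,\ \sum t_i=N\}$, define
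\[
\sigma(s)=\alpha+\sum_{i=1}^Nt_i\,\omega(s-s_i),\qquad a(s)=\ve\,\sigma(s)^{1/(k-1)} .
\]
Then $|\sigma'|,|\sigma''|\leq\sigma$, so the first two derivatives of $\log a$ are $O(1)$. Moreover, $\sigma(s_i)\geq t_i$, $\int\sigma\,ds\asymp\ell$, and $a\asymp_*\ve$. We also set
\[
x_*=\frac{k-2}{k+1}\log\frac1\ve,\qquad \delta=\ve e^{-x_*}=\ve^{(2k-1)/(k+1)}.
\]
Because $k\geq4$, we have
\begin{equation}\label{eq:exponents}
\ve^{k-1}=o(\delta^2),\qquad \ve^{k-2}=o(\delta),\qquad \ve^{k-2}=o(\ve^{(k-1)/2}),\qquad \ve^2=o(\delta).
\end{equation}

Fix a smooth function $\chi$ with $\chi(d)=d$ on $[0,2]$, $0\leq\chi'\leq1$, $\chi''\geq-\frac14$, and $\chi$ constant on $[10,\infty)$. Fix a cutoff $0\le\zeta\le1$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Our domain, which includes $p_0$, is
\[
\Omega=\Omega_t=\{y^2>\varphi(\theta)\},\qquad \varphi=\max\bigl\{\chi(d)-\zeta(d)a(s)^2,\ \zeta(d)e^{-2x_*}a(s)^2\bigr\}.
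\]

\begin{lemma}
The domain $\Omega$ is bounded and convex, and it contains the ball $\{y\geq4\}$.
\end{lemma}

\begin{proof}
We have $0<\varphi\leq10$, so only convexity needs proof. Along unit speed geodesics of $\Sigma$ that miss $\Gamma$, both functions in the maximum have first derivative at most $2$ in absolute value and second derivative at least $-1$. By approximation, $|\varphi'|\leq2$ and $\varphi''\geq-1$ hold in the sense of distributions along every geodesic.

In the Klein model centered at $p_0$, the Euclidean radius is $\tanh r$, and $\Omega=\{\coth r>f\}$ with $f=(1+\varphi/L^2)^{1/2}\geq1$. Along the great circles of the unit sphere, $f''+f\geq-\frac12-\frac14+1>0$. Thus the $1$-homogeneous extension of $f$ is convex, and so is $\Omega$.
\end{proof}

Let $y_1\in(0,\frac12)$ be the small constant, depending only on $n$, that will be fixed in Lemma \ref{lem:barriers}. On the \emph{fin} $\Phi=\Omega\cap\{y<y_1\}$, we use the functions
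\[
x=\log\frac{a(s)}{y},\qquad q=\frac dy,\qquad h=y+\frac{a^2}{y}=2a\cosh x .
\]
In these terms,
\[
\Phi=\{y<y_1,\ x<x_*,\ q<h\}.
\]
The function $q$ is comparable to the hyperbolic distance from the cone over $\Gamma$. So for fixed $s$, the fin has the $\cosh$ profile of \cite{BCNSWW}, with its neck at $x=0$. We name three parts of $\partial\Phi$: the \emph{top} $\{y=y_1\}$, the \emph{side} $\{q=h\}$, and the \emph{bottom} $\{x=x_*\}$. Away from the bottom, $\partial\Omega$ is smooth. On $\Phi$ we have $y\geq c_*\delta$ and $y\leq h\leq y+o(1)$. Finally, the \emph{rim} and the \emph{body} are
\[
R=\Phi\cap\{x>0\},\qquad K=\Omega\cap\{y>y_1/2\}.
\]

Write $z=(y^2+a^2)w$ with $|w|<1$. In the coordinates $(x,s,w)$ on $\Phi$, the volume element is
\begin{equation}\label{eq:volume}
dV=J\,dx\,d\lambda,\qquad J=\bigl(1+O(y^2+a^2)\bigr)m(x),
\end{equation}
where $m(x)=e^x\cosh^kx$ and $d\lambda=2^ka^{k-1}\,ds\,dw$. Let $\Lambda$ be the total mass of $\lambda$, and let $I=\int_0^{x_*}m\,dx$. Then
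\begin{equation}\label{eq:sizes}
\Lambda\asymp\ve^{k-1}\ell,\qquad I\asymp\ve^{2-k},\qquad |R|\sim\Lambda I\asymp_*\ve,\qquad |\Omega|\asymp\ell .
\end{equation}
For the last estimate, note that the balls $\{y\geq4\}$ and $\{y\geq y_1\}$ have volume comparable to $|\Sigma|$, and that $|\Phi\setminus R|\leq C\ell$ by \eqref{eq:volume}.

\subsection{Estimates valid on all convex domains}

The fin is very thin, so we need estimates that do not see the shape of the domain. In the next two lemmas, $\Omega$ is any bounded convex domain in $\Ho^n$. For $p\in\overline\Omega$, write $V_\rho(p)=\Omega\cap B_\rho(p)$.

\begin{lemma}\label{lem:local}
The Poincar\'e inequality holds on $V_2(p)$ with a constant depending only on $n$. Let $0<\mu\leq1$ and $b\in\R$, and let $v$ solve $\Delta v+\mu v=b$ in $\Omega$ with Neumann boundary conditions. Then, for some $\kappa=\kappa(n)>0$,
\begin{equation}\label{eq:holder}
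\|v\|_{C^{0,\kappa}(V_1(p))}\leq C\Bigl(\frac1{|V_2(p)|}\int_{V_2(p)}v^2\Bigr)^{1/2}+C|b|.
\end{equation}
If $b=1$ and $v\geq0$, then for all $p,p'\in\overline\Omega$,
\begin{equation}\label{eq:harnack}
1+v(p)\leq e^{C(1+\dist(p,p'))}\bigl(1+v(p')\bigr).
\end{equation}
\end{lemma}

\begin{proof}
The Klein model centered at $p$ maps the sets $V_\rho(p)$, $\rho\leq10$, to Euclidean convex sets with bounded distortion. They therefore satisfy volume doubling and the scale-invariant Poincar\'e inequality \cite{PW,Bebendorf}, with constants depending only on $n$. These two properties imply the parabolic Harnack inequality, the $L^2$ mean value inequality, and the H\"older estimate for the Neumann heat equation, up to the boundary and with constants depending only on the doubling and Poincar\'e constants \cite{Sturm,SC}.

We apply these results to the solution $e^{-\mu\tau}v+b(1-e^{-\mu\tau})/\mu$ of the heat equation, $0<\tau<4$. This gives \eqref{eq:holder}. If $b=1$ and $v\geq0$, the solution is nonnegative, and it is comparable to $1+v$ for $\tau\geq1$. Chaining the Harnack inequality along the geodesic from $p$ to $p'$ gives \eqref{eq:harnack}.
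\end{proof}

\begin{lemma}\label{lem:stability}
Suppose that $p_0\in\Omega$ and that $\mu_2(\Omega)<1$ is simple, with an eigenfunction $u$ normalized by $\max u=1$ and $u(p_0)>0$. Let $\Omega_j$ be convex domains converging to $\Omega$ in the Hausdorff distance. Then $\mu_2(\Omega_j)\to\mu_2(\Omega)$, and $\mu_2(\Omega_j)$ is simple for large $j$. With the same normalization, its eigenfunction satisfies $u_j(p^j)\to u(p)$ whenever $p^j\in\overline{\Omega_j}$ and $p^j\to p$.
\end{lemma}

\begin{proof}
In the Klein model centered at $p_0$, map $\Omega$ to $\Omega_j$ by a dilation along each ray. These maps are uniformly bi-Lipschitz and converge to the identity. Their differentials converge almost everywhere, because gradients of convergent convex functions do. The pulled back Dirichlet forms and $L^2$ norms thus have uniformly elliptic, bounded coefficients that converge almost everywhere. By the min-max principle and Rellich's theorem, all eigenvalues converge, and the $L^2$-normalized second eigenfunctions converge in $L^2$ up to sign. By \eqref{eq:holder}, the convergence is uniform.
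\end{proof}

\section{Sketch of the proof of Theorem \ref{thm:main}}\label{sec:sketch}

From now on, $\Omega=\Omega_t$ and $\mu=\mu_2(\Omega)$. For a second eigenfunction with $\max u=1$, we study
\begin{equation}\label{eq:F}
F=\frac{1-u}{\mu},\qquad\text{which satisfies}\qquad F\geq0,\quad \Delta F+\mu F=1,\quad\partial_\nu F=0 .
\end{equation}
The hot spots are the zeros of $F$.

\subsection*{The second eigenvalue}
By \eqref{eq:volume}, the fin is modeled on the operator $m^{-1}\partial_x\,m\,\partial_x$. This operator annihilates the function
\[
P(x)=\int_{-\infty}^x\frac{dx'}{m(x')}\asymp\min\bigl(1,e^{(k-1)x}\bigr).
\]
Write $P_\infty=P(\infty)$. We show that $\mu$ is very close to
\[
\mu_0=\frac1{P_\infty I}\asymp\ve^{k-2}.
\]
The error is so small that $u$ has almost no energy left to vary along the rim.

\subsection*{The second eigenfunction}
It follows that $u$ is almost equal to $1$ on the body and to a negative constant at the bottom. Barriers built from $P$ then show that heat leaves through the fin at a rate comparable to $\sigma(s)$, and that no hot spot lies deep in the fin.

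\subsection*{The choice of $t$}
Suppose that for every $t$ some hot spot lies near the boundary. Brouwer's theorem then gives a $t$ for which $F$ is bounded near every place where $t_i>0$. Elsewhere $\sigma$ is small, and the maximum principle bounds $F$ on the ball $\{y\geq4\}$, independently of $L$. This is impossible for large $L$, because $F\geq0$ and $\Delta F\geq\frac12$ on that ball.

\section{The second eigenvalue}\label{sec:eigenvalue}

Fix a smooth nonincreasing function $\xi(y)$ that equals $1$ for $y\leq y_1/2$ and $0$ for $y\geq y_1$. We will use that $|\nabla x|^2=1+O(y^2)$, that $Pm\leq C$ for $x\leq0$, and that $P_\infty-P\leq C/m$ for $x\geq0$. Since $y=ae^{-x}$ and $k\geq4$, we also have, for fixed $s$,
\begin{equation}\label{eq:error}
\int_{-\infty}^\infty\frac{y^2+a^2}{m}\,dx=a^2\int_{-\infty}^\infty\frac{e^{-2x}+1}{m}\,dx\leq Ca^2 .
\end{equation}

\begin{lemma}[Bound from above]\label{lem:above}
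$\mu\leq(1+O_*(\ve))\mu_0$.
\end{lemma}

\begin{proof}
Let $v=\xi(y)P(x)$ on $\Phi$, and extend it by zero. Where $y\geq y_1/2$, we have $|\nabla v|=O_*(\ve^{k-1})$. So \eqref{eq:volume} and \eqref{eq:error} give
\[
\int_\Omega|\nabla v|^2\leq(1+O_*(\ve^2))\Lambda P_\infty .
\]
On the rim, $y\leq a$, and therefore
\[
\int_\Omega v^2\geq(1-O_*(\ve^2))\Lambda\bigl(P_\infty^2I-Cx_*\bigr)\geq(1-O_*(\ve))\Lambda P_\infty^2I\asymp_*\ve .
\]
Finally, $0\le\int_\Omega v\leq C_*\Lambda(I+\log\frac1\ve)=O_*(\ve)$. Subtracting the mean of $v$ thus lowers $\int v^2$ by $O_*(\ve^2)$. The Rayleigh quotient of the resulting function gives the bound.
\end{proof}

For the opposite inequality, let $u$ be any second eigenfunction, normalized for now by $\int_\Omega u^2=\ve$. Let $\bar u$ be its mean over $K$, and let $v=u-\bar u$. Denote by $\nabla'$ the component of the gradient orthogonal to $\partial_r$, and set
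\[
E=\int_\Omega|\nabla u|^2=\mu\ve=O_*(\ve^{k-1}),\qquad E'=\int_{\Omega\setminus K}|\nabla'u|^2 .
\]

\begin{prop}[Bound from below]\label{prop:below}
We have $\mu=(1+O_*(\ve))\mu_0$ and $E'=O_*(\ve^k)$. Moreover, for $0\leq j\leq x_*$,
\begin{equation}\label{eq:tails}
\int_{\Omega\setminus R}v^2\leq C_*E\log\frac1\ve,\qquad \int_{\{0<x<x_*-j\}}v^2\leq C_*e^{-j}\ve .
\end{equation}
\end{prop}

\begin{proof}
The body $K$ is convex and has diameter at most $C_*$, so $\int_Kv^2\leq C_*E$. Let $v_0(s,w)$ be the value of $v$ at $y=y_1/2$. The one-dimensional Sobolev inequality in $x$, applied on $\{y_1/2<y<y_1\}$, gives $\int v_0^2\,ds\,dw\leq C_*E$.

At fixed $(s,w)$, we have $\partial_xr=\tanh r$ and $\partial_xz=-2y^2w$. Hence $|\partial_xu|\leq|\partial_ru|+2y|\nabla'u|$, and
\[
(\partial_xu)^2\leq(1+8y^2)\bigl(|\nabla u|^2-\tfrac12|\nabla'u|^2\bigr).
\]
Let $\eta(s,w)=\int(|\nabla u|^2-\frac12|\nabla'u|^2)J\,dx$, where the integral runs from $y=y_1/2$ to the bottom. Then $\int\eta\,d\lambda\leq E-\frac12E'$. By the Cauchy--Schwarz inequality, on $\Omega\setminus K$,
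\[
|v-v_0|^2\leq\eta\int_{-\infty}^x\frac{1+C(y^2+a^2)}{m}\,dx',
\]
where the integrand is taken to be zero for $y>y_1/2$. The last integral is at most $CP(x)$, and by \eqref{eq:error} it is also at most $P_\infty+O_*(\ve^2)$.

For $x<0$, we use $v^2\leq2v_0^2+CP\eta$. Here $Pm\leq C$, the range of $x$ has length $O_*(\log\frac1\ve)$, and $a^{k-1}\int m\,dx\leq C$. This gives the first estimate in \eqref{eq:tails}.

For $x>0$, we use $v^2\leq(1+O_*(\ve))P_\infty\eta+2\ve^{-1}v_0^2$. Since $\ve^{-1}a^{k-1}I=O_*(1)$, integration gives
\[
\int_Rv^2\leq(1+O_*(\ve))\,\mu_0^{-1}\bigl(E-\tfrac12E'\bigr)+O_*(E).
\]
If we integrate only over $0<x<x_*-j$, then $I$ is replaced by at most $Ce^{-j}I$. With Lemma \ref{lem:above}, this gives the second estimate in \eqref{eq:tails}.

Because $u$ has mean zero, $E/\mu=\int u^2\leq\int v^2$. We insert the bounds above and use $\mu\log\frac1\ve=O_*(\ve)$ to get
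\[
1\leq(1+O_*(\ve))\frac{\mu}{\mu_0}\Bigl(1-\frac{E'}{2E}\Bigr)+O_*(\ve).
\]
Together with Lemma \ref{lem:above}, this forces $\mu=(1+O_*(\ve))\mu_0$ and $E'=O_*(\ve)E$.
\end{proof}

\section{The shape of $u$}\label{sec:shape}

We first correct $P(x)$ to obtain barriers on the fin. We then determine $u$ on the body and at the bottom, and use the barriers to bound $F$ in between.

\subsection{Barriers on the fin}

\begin{lemma}\label{lem:barriers}
If $y_1=y_1(n)$ is small enough, there are smooth functions $P_+$, $P_-$, $Q$ on $\overline\Phi$ such that
\[
P_\pm\asymp P(x),\quad Q\asymp yP(x),\quad|\nabla P_\pm|+|\nabla Q|\leq CP(x),\quad |\Delta P_\pm|\leq CQ,\quad -\Delta Q\asymp Q .
\]
On the side, $\partial_\nu P_+>0$, $\partial_\nu P_-<0$, and $\partial_\nu Q>0$.
\end{lemma}

\begin{proof}
Recall that $q\leq h$ and $y\leq h\leq2y_1$ on $\overline\Phi$. We have $\Delta=\partial_r^2+(k+1)\coth r\,\partial_r+y^2\Delta_\Sigma$. By \eqref{eq:fermi}, $|\nabla\log a|=O(y)$, $\Delta\log a=O(y^2)$, and
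\[
|\nabla x|^2=1+O(y^2),\qquad\Delta x=k+1+O(y^2),\qquad\Delta q^2=2k+O(h^2).
\]
The unit vector $e=y^{-1}\nabla d$ is orthogonal to $\partial_r$ and $\nabla s$, hence to $\nabla x$ and $\nabla h$. Also,
\[
\nabla q=e+q(\nabla x-\nabla\log a),\qquad\nabla h=h(\tanh x\,\nabla x+\nabla\log a),\qquad\Delta h=O(h).
\]

We adjust $x$ so that it almost satisfies the Neumann condition. Let
\[
X_\pm=x+\tfrac12q^2\beta_\pm,\qquad\beta_\pm=\tanh x-1\pm h .
\]
Then $X_\pm=x+O(h^2)$, and $\nabla X_\pm=\nabla x+q\beta_\pm e+O(h^2)$ with an error orthogonal to $e$. Consequently,
\begin{equation}\label{eq:X}
|\nabla X_\pm|^2=1+O(h^2),\qquad\Delta X_\pm=1+k\tanh x+O(h).
\end{equation}
On the side, an outward normal is
\[
\tilde\nu=\nabla(q-h)=e+h(1-\tanh x)\nabla x-2h\nabla\log a .
\]
Since $\nabla x\cdot\nabla\log a=O(y^2)$, we find
\begin{equation}\label{eq:normal}
\tilde\nu\cdot\nabla X_\pm=\pm h^2+O(h^3),\qquad\tilde\nu\cdot\nabla\log a=O(h^3).
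\end{equation}

Define
\[
P_\pm=P(X_\pm),\qquad Y=ae^{-X_-},\qquad Q=YP_+ .
\]
We have $Y\asymp y$ and $P'\leq CP$, which give the bounds on sizes and gradients. The signs of the normal derivatives follow from \eqref{eq:normal}. Since $P''=-(1+k\tanh x)P'$, equation \eqref{eq:X} gives $\Delta P_\pm=O(hP')$. Moreover, $hP'=y(1+e^{2x})/m\leq CyP$. Hence $|\Delta P_\pm|\leq CQ$.

Next, $\nabla\log Y=-\nabla x+O(h)$ and $\Delta Y=Y(-k\tanh x+O(h))$. Therefore
\[
\Delta Q=-Y\bigl(2P'+kP\tanh x+O(h)P\bigr).
\]
It remains to check that $2P'+kP\tanh x\geq cP$. For $x\geq0$, this holds because the left side is positive and has a positive limit. For $x<0$, note that $e^{|x|}/\sinh|x|$ decreases with $|x|$. So
\[
P(x)\leq\frac{e^{|x|}}{\sinh|x|}\int_{|x|}^\infty\frac{\sinh x'}{\cosh^kx'}\,dx'=\frac{P'(x)}{(k-1)\tanh|x|},
\]
and $2P'+kP\tanh x\geq(2-\frac k{k-1})P'\geq cP$. We now fix $y_1$ small enough to absorb the errors.
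\end{proof}

Let $\Psi=P_++CQ$, with $C$ large. By Lemma \ref{lem:barriers},
\begin{equation}\label{eq:Psi}
\Psi\asymp P(x),\qquad\Delta\Psi\leq-cy\Psi,\qquad\partial_\nu\Psi>0\text{ on the side}.
\end{equation}

\begin{lemma}\label{lem:comparison}
Let $f$ be continuous on the closure of $\Omega\setminus K$ and smooth away from the bottom. Suppose that $(\Delta+\mu)f\geq0$, that $\partial_\nu f\leq0$ on the side, that $f\leq0$ on the bottom, and that $f\leq b$ on $\{y=y_1/2\}$, where $b\geq0$. Then $f\leq(1+o(1))b$.
\end{lemma}

\begin{proof}
By \eqref{eq:Psi},
\[
-\Delta\sqrt\Psi\geq cy\sqrt\Psi\geq c_*\min\bigl(\delta,\ve^{(k-1)/2}\bigr).
\]
By \eqref{eq:exponents}, $\mu$ is of smaller order than the right side. We can thus choose $\rho=o(1)$, $\rho>0$, so that $Z=1+\rho\sqrt\Psi$ satisfies $(\Delta+\mu)Z<0$. Also, $\partial_\nu Z>0$ on the side. A positive maximum of $f/Z$ can then occur only on $\{y=y_1/2\}$. Hence $f\leq bZ$.
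\end{proof}

\subsection{The values on the body and at the bottom}

\begin{prop}\label{prop:shape}
The eigenvalue $\mu$ is simple. It has an eigenfunction with $\max u=1$ such that $u=1-o(1)$ on $K$, and $F\asymp\ve^{1-k}$ on the bottom.
\end{prop}

\begin{proof}
Let $u$ be any second eigenfunction with $\int u^2=\ve$, and keep the notation of Proposition \ref{prop:below}.

We first show that $u$ is almost constant near the bottom. Let $U(s)$ be the average of $u$ over $x_*-1<x<x_*$ and $|w|<1$, with respect to $dx\,dw$. In this region, $dV\asymp_*\ve\,dx\,ds\,dw$ and $|\partial_su|\leq C|\partial_ru|+C_*\delta^{-1}|\nabla'u|$. By Proposition \ref{prop:below} and \eqref{eq:exponents},
\[
\int U'(s)^2\,ds\leq C_*\ve^{-1}\bigl(E+\delta^{-2}E'\bigr)=O_*\bigl(\mu+\ve^{k-1}\delta^{-2}\bigr)=o(1).
\]
So $U=U_0+o(1)$ uniformly, where $U_0=U(0)$.

Fix $j\geq1$, and let $p\in\overline\Phi$ satisfy $x(p)\geq x_*-j$. The fibers on which only $w$ varies have diameter $o(1)$, so \eqref{eq:volume} gives $|V_2(p)|\geq c_*\ve\delta$, with $c_*$ depending also on $j$. The mean of $u$ on $V_2(p)$ is thus $O_*(\delta^{-1/2})$. We apply \eqref{eq:holder} and the Poincar\'e inequality to $u$ minus this mean. The oscillation of $u$ on $V_1(p)$ is then at most
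\[
C_*\Bigl(\frac{E}{\ve\delta}\Bigr)^{1/2}+C_*\mu\delta^{-1/2}=O_*\bigl((\mu/\delta)^{1/2}\bigr)=o(1).
\]
The slices $\{s=\text{const},\ x\geq x_*-j\}$ have diameter $O(j)$. We conclude that, for each fixed $j$,
\begin{equation}\label{eq:constant}
u=U_0+o(1)\quad\text{uniformly on }\{x\geq x_*-j\}.
\end{equation}

We next compute $\bar u$. We have $\ve\leq\int v^2\leq C_*\ve$ by \eqref{eq:tails}, and $\bar u|\Omega|=-\int v$. So $\bar u=o(1)$, and \eqref{eq:constant} holds for $v$ as well. The set $\{x\geq x_*-j\}$ fills all but a fraction $O(e^{-j})$ of $R$. By \eqref{eq:tails}, it carries at least half of $\int v^2$ when $j$ is large. Hence $|U_0|\asymp_*1$, and we choose the sign of $u$ so that $U_0<0$.

By \eqref{eq:tails} and the Cauchy--Schwarz inequality, the set $\Omega\setminus R$ contributes $o(\ve)$ to $\int v$, and the set $\{0<x<x_*-j\}$ contributes $O_*(e^{-j/2}\ve)$. Letting $\ve\to0$ and then $j\to\infty$, we obtain
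\begin{equation}\label{eq:ubar}
\bar u\sim\frac{|U_0||R|}{|\Omega|}\asymp_*\ve .
\end{equation}
In particular, no second eigenfunction has mean zero on $K$. Thus $\mu$ is simple.

For $p\in\overline K$, the set $V_2(p)$ lies in $\Omega\setminus R$ and has volume at least $c_*$. Since $\Delta v+\mu v=-\mu\bar u$, estimates \eqref{eq:holder} and \eqref{eq:tails} give $v=o(\ve)$ on $K$. So $u\sim\bar u$ on $K$. As $u<0$ on the bottom, Lemma \ref{lem:comparison} shows that $M:=\max u\sim\bar u$.

The required eigenfunction is $u/M$. On the bottom, \eqref{eq:ubar}, Proposition \ref{prop:below}, and \eqref{eq:sizes} give
\[
F=\frac{M-u}{\mu M}\sim\frac{|U_0|}{\mu\bar u}\sim\frac{|\Omega|}{\mu_0\Lambda I}=\frac{P_\infty|\Omega|}{\Lambda}\asymp\ve^{1-k}.\qedhere
\]
\end{proof}

From now on, $u$ is normalized as in Proposition \ref{prop:shape}, and $F=F_t$ is defined by \eqref{eq:F}. Note that the constants in the estimate $F\asymp\ve^{1-k}$ do not depend on $\alpha$ or $L$.

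\subsection{An upper bound on $F$}

\begin{lemma}\label{lem:upper}
There are a constant $C_1=C_1(n)\geq1$ and a smooth function $G\geq0$ on $\overline\Omega$, vanishing for $y\geq y_1$, such that:
\begin{enumerate}
\item $G\geq F$ on the bottom, and $\partial_\nu G\geq0$ on the rest of $\partial\Omega$;
\item $(\Delta+\mu)G\leq0$ for $y\leq y_1/2$, and $(\Delta+\mu)G\leq C_1\sigma(s)$ for $y_1/2\leq y\leq y_1$;
\item $\mu\max_{\overline\Omega}(F-G)\leq o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G=C\ve^{1-k}\xi(y)\Psi$, with $C$ so large that $G\geq F$ on the bottom. Since $\Omega$ is star-shaped about $p_0$, we have $\partial_\nu y\leq0$, so $\partial_\nu\xi\geq0$. With \eqref{eq:Psi}, this proves (1). The first part of (2) follows from \eqref{eq:Psi}, because $\mu=o(\delta)$ and $y\geq c_*\delta$. Where $y\geq y_1/2$, the functions $\Psi$, $|\nabla\Psi|$, and $|\Delta\Psi|$ are $O(a^{k-1})=O(\ve^{k-1}\sigma)$. This gives the second part. Finally, $\mu F=o(1)$ on $\overline K$, and Lemma \ref{lem:comparison} applied to $F-G$ gives (3).
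\end{proof}

We now fix
\[
\alpha=\frac1{4C_1}.
\]
In particular, $\alpha$ depends only on $n$.

\subsection{A lower bound on $F$}

\begin{lemma}\label{lem:lower}
There is $y_2=y_2(n)\in(0,y_1/2)$ such that $F\geq c\,\ve^{1-k}P(x)$ on $\overline\Omega\cap\{y\leq y_2\}$. In particular, every hot spot lies in $\{y>y_2\}$.
\end{lemma}

\begin{proof}
We have $\ve^{1-k}Q\geq c$ on $\Phi$. Indeed, $\ve^{1-k}Q\asymp\sigma y^{2-k}\geq\alpha$ for $x\leq0$, while $\ve^{1-k}Q\geq c_*\ve^{1-k}\delta\to\infty$ for $x\geq0$. Let
\[
W=c_1\ve^{1-k}(P_--HQ),
\]
where $c_1=c_1(n)$ is so small that $W\leq F$ on the bottom for every $H>0$. By Lemma \ref{lem:barriers}, we can choose $H=H(n)$ so large that $W\leq0\leq F$ on the top and $\Delta W>1\geq\Delta F$ in $\Phi$. On the side, $\partial_\nu(W-F)<0$. The maximum principle gives $F\geq W$. Finally, $HQ\leq\frac12P_-$ when $y$ is small enough.
\end{proof}

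\section{Locating the maximum}\label{sec:max}

For $i=1,\dots,N$, let $p_i$ be the point with $y=y_2$ and $\theta=\gamma(s_i)$. These points lie in $\Omega_t$ for every $t$. By Lemma \ref{lem:lower},
\begin{equation}\label{eq:ti}
F_t(p_i)\geq c\,\sigma(s_i)\geq c\,t_i .
\end{equation}

\begin{prop}\label{prop:tuning}
Let $A>0$. If $L$ is large in terms of $n$ and $A$, and $\ve$ is small in terms of $n$ and $L$, then there is $t\in\mathcal T$ such that $F_t(p_i)>A$ for all $i$.
\end{prop}

\begin{proof}
Suppose instead that $\min_iF_t(p_i)\leq A$ for every $t\in\mathcal T$. By Lemma \ref{lem:stability} and Proposition \ref{prop:shape}, the functions
\[
g_i(t)=\max\{0,\ A+1-F_t(p_i)\}
\]
are continuous. Their sum is at least $1$, so $t\mapsto Ng(t)/\sum_ig_i(t)$ is a continuous map from $\mathcal T$ to itself. Let $t$ be a fixed point, which exists by Brouwer's theorem. Then
\begin{equation}\label{eq:active}
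F(p_i)\leq A+1\quad\text{whenever }t_i>0 .
\end{equation}
By \eqref{eq:ti}, it follows that $t_i\leq C(A+1)$ for all $i$.

Let $S$ be the maximum of $F-G$ on $\overline\Omega$, attained at a point $p$. We first bound $S$ from below. On the ball $\{y\geq4\}$, whose radius is at least $\log(L/2)$, we have $G=0$ and $\Delta F=u\geq\frac12$. The mean of $F$ over $\partial B_r(p_0)$ is nonnegative at $r=0$, and its derivative is at least $|B_r|/(2|\partial B_r|)$. This ratio is bounded below for $r\geq1$. Therefore
\begin{equation}\label{eq:Slarge}
S\geq c\log L .
\end{equation}

We now bound $S$ from above. Since $S>0$, the point $p$ is not on the bottom. On the rest of the boundary, which is smooth, $\partial_\nu(F-G)\leq0$. The maximum principle and Hopf's lemma then give, at $p$,
\[
0\geq\Delta(F-G)=1-\mu S-(\Delta+\mu)G .
\]
By Lemma \ref{lem:upper}(3), $(\Delta+\mu)G(p)\geq\frac12$. By Lemma \ref{lem:upper}(2), we must have $y_1/2\leq y(p)\leq y_1$ and $\sigma(s(p))\geq1/(2C_1)=2\alpha$. Thus
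\[
\sum_it_i\,\omega(s(p)-s_i)\geq\alpha .
\]
The terms with $|s(p)-s_i|>\rho$ add up to at most $C(A+1)e^{-\rho}$. So there is an index $i$ with $t_i>0$ for which $|s(p)-s_i|$ is bounded in terms of $n$ and $A$. The same is then true of $\dist(p,p_i)$. By \eqref{eq:active} and the Harnack inequality \eqref{eq:harnack},
\[
S\leq F(p)\leq C(n,A).
\]
This contradicts \eqref{eq:Slarge} when $L$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $L$ be so large that $\{y\geq4\}$ has radius greater than $D+1$. Suppose that a hot spot $p$ of some $\Omega_t$ lies within distance $D$ of $\partial\Omega_t$. On $\partial\Omega_t$ we have $y<4$, and $|\nabla\log y|=\coth r\leq2$ for $r\geq1$. With Lemma \ref{lem:lower}, this gives
\[
y_2<y(p)\leq4e^{2D}.
\]
By Lemma \ref{lem:curve}, $\theta(p)$ is within distance $C$ of some $\gamma(s_i)$. Moving radially to $\{y=y_2\}$ and then along that sphere, we see that $\dist(p,p_i)\leq C(1+D)$. Since $F_t(p)=0$, inequality \eqref{eq:harnack} gives $F_t(p_i)\leq A$ for a constant $A$ that depends only on $n$ and $D$.

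Apply Proposition \ref{prop:tuning} with this $A$, taking $\ve$ so small that $\mu<\min(1,1/D)$. For the resulting $t$, every hot spot is at distance greater than $D$ from $\partial\Omega_t$. The eigenvalue is simple by Proposition \ref{prop:shape}.

It remains to smooth the domain. In the Klein model, approximate $\Omega_t$ by smooth convex bodies with positive definite second fundamental form. This property is projectively invariant, so the approximations are strictly convex in $\Ho^n$. By Lemma \ref{lem:stability}, their second eigenvalues are eventually simple and less than $1/D$, and their hot spots accumulate only at hot spots of $\Omega_t$. Any sufficiently close approximation has the required properties.
\end{proof}

\section{Heuristic argument}\label{sec:heuristic}

This section is not used in the proof. Think of the body as a uniformly heated room and of the rim as a cold pipe running along its wall. If heat is removed evenly over the wall, the center of a hyperbolic ball of radius $r$ is warmer than the wall by an amount that grows linearly in $r$. The pipe is only dense at unit scale, so it leaves warm patches on the wall, but their excess temperature is bounded. For a large ball, the center wins.

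The dimension enters when we ask that this state be the \emph{second} eigenfunction. Modes that vary along the pipe must cost more than the mode that is constant along it. For a general depth $\delta$, the neck has conductance about $\ve^{k-1}$ and the rim has volume about $\ve^{2k}\delta^{-(k+1)}$. Their ratio $(\delta/\ve)^{k+1}$ is the natural frequency of the rim, and it is small only if $\delta\ll\ve$. The constant mode has to be balanced by the body, which raises its eigenvalue by about $\ve^{k-1}$. A mode that varies along the rim pays about $\delta^2$ instead. We therefore need
\[
\ve^{k-1}\ll\delta^2\ll\ve^2,
\]
which is possible exactly when $k>3$, that is, when $n\geq6$. Dimension five is the borderline for this construction. Whether the conjecture holds for convex domains in $\Ho^3$, $\Ho^4$, and $\Ho^5$ remains open.

\begin{thebibliography}{99}

\bibitem{AHH} J.~M. Arrieta, J.~K. Hale, and Q.~Han, Eigenvalue problems for nonsmoothly perturbed domains, \emph{J. Differential Equations} 91 (1991), 24--52.

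\bibitem{AB} R.~Atar and K.~Burdzy, A starlike 3-dimensional counterexample to the hot spots conjecture, arXiv:2610.19908.

\bibitem{BB} R.~Ba\~nuelos and K.~Burdzy, On the ``hot spots'' conjecture of J.~Rauch, \emph{J. Funct. Anal.} 164 (1999), 1--33.

\bibitem{Bebendorf} M.~Bebendorf, A note on the Poincar\'e inequality for convex domains, \emph{Z. Anal. Anwendungen} 22 (2003), 751--756.

\bibitem{BCNSWW} T.~Bourni, J.~Clutterbuck, X.~H. Nguyen, A.~Stancu, G.~Wei, and V.-M. Wheeler, The vanishing of the fundamental gap of convex domains in $\mathbb H^n$, \emph{Ann. Henri Poincar\'e} 23 (2022), 595--614.

\bibitem{Burdzy} K.~Burdzy, The hot spots problem in planar domains with one hole, \emph{Duke Math. J.} 129 (2005), 481--502.

\bibitem{BW} K.~Burdzy and W.~Werner, A counterexample to the ``hot spots'' conjecture, \emph{Ann. of Math.} 149 (1999), 309--317.

\bibitem{dDP} J.~de Dios Pont, Convex sets can have interior hot spots, arXiv:2412.06344.

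\bibitem{DHT} J.~de Dios Pont, A.~W. Hsu, and M.~A. Taylor, Sharp bounds on the failure of the hot spots conjecture, arXiv:2508.16321.

\bibitem{DJYZ} H.~Deng, X.~Jiang, X.~Yang, and J.~Zou, Strict hot spots of second Neumann eigenfunctions on simply connected Lipschitz domains in two-dimensional space forms, arXiv:2611.38451.

\bibitem{Hatcher1} L.~Hatcher, Hot spots in domains of constant curvature, arXiv:2508.13353.

\bibitem{Hatcher2} L.~Hatcher, Hot spots in convex hyperbolic planar domains with small eigenvalues, arXiv:2605.21621.

\bibitem{JN} D.~Jerison and N.~Nadirashvili, The ``hot spots'' conjecture for domains with two axes of symmetry, \emph{J. Amer. Math. Soc.} 13 (2000), 741--772.

\bibitem{JM} C.~Judge and S.~Mondal, Euclidean triangles have no hot spots, \emph{Ann. of Math.} 191 (2020), 167--211; erratum, 195 (2022), 337--362.

\bibitem{KKM} B.~Knaster, C.~Kuratowski, and S.~Mazurkiewicz, Ein Beweis des Fixpunktsatzes f\"ur $n$-dimensionale Simplexe, \emph{Fund. Math.} 14 (1929), 132--137.

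\bibitem{Miyamoto} Y.~Miyamoto, The ``hot spots'' conjecture for a certain class of planar convex domains, \emph{J. Math. Phys.} 50 (2009), 103530.

\bibitem{OpenAI} OpenAI, Strict hot spots and absence of interior critical points on smooth simply connected planar domains, preprint (2026), github.com/openai/math.

\bibitem{PW} L.~E. Payne and H.~F. Weinberger, An optimal Poincar\'e inequality for convex domains, \emph{Arch. Rational Mech. Anal.} 5 (1960), 286--292.

\bibitem{Rauch} J.~Rauch, Five problems: an introduction to the qualitative theory of partial differential equations, in \emph{Partial Differential Equations and Related Topics}, Lecture Notes in Math. 446, Springer, 1975, 355--369.

\bibitem{SC} L.~Saloff-Coste, \emph{Aspects of Sobolev-Type Inequalities}, London Math. Soc. Lecture Note Ser. 289, Cambridge University Press, 2002.

\bibitem{Sturm} K.-T. Sturm, Analysis on local Dirichlet spaces III. The parabolic Harnack inequality, \emph{J. Math. Pures Appl.} 75 (1996), 273--297.

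\end{thebibliography}

\end{document}
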